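\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\BoA}{\mathbf{A}}
\newcommand{\BoC}{\mathbf{C}}
\newcommand{\BoP}{\mathbf{P}}
\newcommand{\BoQ}{\mathbf{Q}}
\newcommand{\BoU}{\mathbf{U}}
\newcommand{\BoZ}{\mathbf{Z}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\FM}{\mathfrak{M}}
\newcommand{\FU}{\mathfrak{U}}
\newcommand{\FZ}{\mathfrak{Z}}
\newcommand{\Coh}{\mathfrak{Coh}}
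\newcommand{\hg}{\hat{\mathfrak{g}}}
\newcommand{\Fs}{\mathfrak{s}}
\newcommand{\Ft}{\mathfrak{t}}
\newcommand{\Fw}{\mathfrak{w}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\HO}{\mathrm{H}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\sst}{\mathrm{ss}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\title[The CoHA of Higgs sheaves on an elliptic curve]{The cohomological Hall algebra of Higgs sheaves on an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the cohomological Hall algebra (CoHA) of Higgs sheaves on an elliptic curve, in all ranks and degrees and with no stability condition. It is the completed enveloping algebra of one half of a Lie superalgebra of type $SHO(3|3)$. The even part of the latter consists of the divergence-free vector fields on $\Gm^2\times\BoA^1$, and the odd part of pairs of functions. The isomorphism is explicit. The proof adapts an idea of Hennecart for the affine plane: the cohomological degree, combined with a second constraint, leaves almost no freedom to the Lie bracket. Here the second constraint is linearity over tautological classes. We also show that the CoHA of the global nilpotent cone is a completed free supercommutative algebra. For the torus scaling the Higgs field, we prove that the equivariant CoHA is topologically generated in ranks $0$ and $1$ without localization, and that the equivariant nilpotent CoHA is a subalgebra of Rees type.
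\end{abstract}

\keywords{Cohomological Hall algebras, Higgs sheaves, elliptic curves, BPS Lie algebras}
\subjclass[2020]{Primary 14H60; Secondary 17B66, 14N35}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Background}
Sala and Schiffmann \cite{SS20} constructed an associative product on the Borel--Moore homology of the stack of all Higgs sheaves on a smooth projective curve $X$, together with nilpotent and equivariant variants. This cohomological Hall algebra (CoHA) is also the algebra attached by Kapranov and Vasserot \cite{KV23} to the surface $T^*X$. By analogy with quivers, it should be governed by a Lie algebra associated with the curve, see \cite{Sch18}. Identifying this Lie algebra and the CoHA is a basic problem of the subject.

The part of rank zero is understood. Minets gave a shuffle description of it \cite{Min20}, and Mellit, Minets, Schiffmann and Vasserot identified it with a half of a $W_{1+\infty}$-algebra \cite{MMSV23}, extending Davison's theorem for $\BoA^2$ \cite{Dav22}. In positive rank, Diaconescu, Porta, Sala, Schiffmann and Vasserot described the nilpotent CoHA for $X=\BoP^1$ in terms of an affine Yangian \cite{DPSSV26}. There are also general structural results. Hennecart and Jindal compute degenerations of CoHAs of $2$-Calabi--Yau categories \cite{HJ26}, and Davison, Hennecart, Kinjo, Schiffmann and Vasserot study CoHAs of symplectic surfaces by means of a coproduct and its primitive elements \cite{DHKSV26}. To our knowledge, the CoHA itself has not been computed for any curve of positive genus.

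We solve this problem in genus one. In that case Fourier--Mukai transforms reduce each individual slope to rank zero, so the question is how different slopes commute. For coherent sheaves over a finite field, the analogous question was answered by Burban and Schiffmann \cite{BS12}, and the answer is the elliptic Hall algebra.

\subsection{Main results}

\subsubsection{Higgs sheaves and divergence-free vector fields}
Let $E$ be a complex elliptic curve. A Higgs sheaf is a pair $(F,\phi)$ of a coherent sheaf on $E$ and an endomorphism. If $F\neq0$, its class $v=(r,d)=(\operatorname{rk}F,\deg F)$ lies in
\[
 \Gamma\coloneqq\{(r,d)\in\BoZ^2\colon r>0,\text{ or }r=0\text{ and }d>0\},
\]
and its slope is $\mu(v)=d/r\in\BoQ\cup\{+\infty\}$. We write $\Coh_v$ and $\FM_v$ for the stacks of coherent sheaves and of Higgs sheaves of class $v$. The CoHA (\S\ref{subsection:product}) is
\[
 \CA=\bigoplus_{v\in\Gamma\cup\{0\}}\CA_v,\qquad \CA_v=\bigoplus_{i\in\BoZ}\HO^{\BM}_{-i}(\FM_v,\BoQ).
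\]
We call $v$ the weight and $i$ the cohomological degree. For $v\in\Gamma$, the Higgs sheaves with $\phi$ scalar form a smooth closed substack $\Coh_v\times\BoA^1\subset\FM_v$ of dimension $1$. Its fundamental class $\be_v\in\CA_v$ has degree $-2$.

We now describe the Lie superalgebra. Let $\CO=\BoQ[x^{\pm1},y^{\pm1},u]$ be the ring of functions on $\Gm^2\times\BoA^1$, with volume form $\Omega=\frac{\rmd x}{x}\wedge\frac{\rmd y}{y}\wedge\rmd u$. The Nambu bracket is defined by $\{f,g,h\}\,\Omega=\rmd f\wedge\rmd g\wedge\rmd h$. We set
\[
 \Fs\coloneqq\{\text{vector fields preserving }\Omega\}\oplus\CO\theta_1\oplus\CO\theta_2,
\]
where vector fields are even and $\theta_1,\theta_2$ are odd. Vector fields have their usual bracket, and
\begin{equation}\label{eq:bracket}
 [X,f\theta_i]=X(f)\theta_i,\qquad[f\theta_i,g\theta_i]=0,\qquad[f\theta_1,g\theta_2]=\{f,g,-\}.
\end{equation}
This is a version for $\Gm^2\times\BoA^1$ of the Lie superalgebra $SHO(3|3)$ of \cite{Kac98,CK99}. What we need about it is proved in Appendix~\ref{appendix}. We give $z^v\coloneqq x^ry^d$ the weight $v=(r,d)$, and we define the cohomological degree by $\deg u=2$, $\deg\partial_u=-2$ and $\deg\theta_i=-1$.

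Let $\Fs^+\coloneqq\bigoplus_{v\in\Gamma}\Fs_v$. We write $\widehat{\BoU}(\Fs^+)$ for the completion of its enveloping algebra, in each weight and degree, along the left ideals generated by $\bigoplus_{\mu(v)<\nu}\Fs_v$ as $\nu\to-\infty$. In other words, we allow infinite sums of PBW monomials whose factors are written by non-increasing slope.

For $f\in\BoQ[u]$, the elements
\[
 \sfa(f)=f\,x\partial_x,\qquad\sfb(f)=f\,y\partial_y,\qquad\sfc_i(f)=\Bigl(\int_0^uf\Bigr)\theta_i
\]
span an abelian subalgebra $\Ft\subset\Fs$ of weight zero, which acts on $\Fs^+$ by the bracket. It acts on $\CA$ as well. Let $\omega\in\HO^2(E)$ be the class of a point and choose $\gamma_1,\gamma_2\in\HO^1(E)$ with $\gamma_2\gamma_1=\omega$. If $\CF$ is the universal sheaf on $\Coh_v\times E$, the K\"unneth decomposition
\begin{equation}\label{eq:kunneth}
 \ch(\CF)=\sum_{k\geq0}\frac1{k!}\Bigl(\sfa(u^k)+\sfc_1(u^k)\gamma_1+\sfc_2(u^k)\gamma_2+\sfb(u^k)\omega\Bigr)
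\end{equation}
defines a degree-preserving map $\Ft\to\HO^*(\Coh_v)$. These tautological classes act on $\CA_v$ by cap product.

\begin{theorem}\label{theorem:main}
There is a unique $\Ft$-linear map $\Phi\colon\Fs^+\to\CA$ such that
\[
 \Phi(x^ry^d\partial_u)=(-1)^{rd+1}\be_{(r,d)}\qquad\text{for all }(r,d)\in\Gamma.
\]
It is a morphism of Lie superalgebras, and it induces an isomorphism of graded topological algebras
\[
 \widehat{\BoU}(\Fs^+)\cong\CA.
\]
\end{theorem}

For example, if $v=(r,d)$, $w=(r',d')$ and $k=rd'-dr'$, the theorem gives
\[
 [\sfc_1(1)\sfc_2(1)\cap\be_v,\be_w]=(-1)^kk\,\be_{v+w}.
\]
The elements of $\Fs^+$ that commute with $\partial_u$ form a half of the Poisson algebra of the torus $\Gm^2$, tensored with an exterior algebra on two generators. Lie algebras of this smaller kind appear in the work of DeHority on Hilbert schemes of elliptic surfaces \cite{DeH23}.

The strategy of the proof comes from Hennecart's paper \cite{Hen26} on the nilpotent CoHAs of $\BoA^2$. There, the perverse filtration and the cohomological degree force each component of the bracket either to vanish or to depend on one scalar, and the nilpotent restriction multiplies it by an Euler class. The stack of all Higgs sheaves of positive rank has no good moduli space, so that perverse filtration is not available. We replace it by the condition that the bracket is $\Ft$-linear. The degree then leaves one scalar for each pair of weights (Lemma~\ref{lemma:hom}), and the Jacobi identity reduces these scalars to two short computations.

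\subsubsection{The nilpotent CoHA and the equivariant deformation}
Let $\Lambda_v\subset\FM_v$ be the global nilpotent cone, where $\phi$ is nilpotent, and let $\CA^{\nil}$ be its CoHA.

\begin{theorem}\label{theorem:nilpotent}
The algebra $\CA^{\nil}$ is supercommutative. It is isomorphic to $\widehat{\Sym}(\Fs^+[-2])$, where the shift raises degrees by $2$ and the completion is as above.
\end{theorem}

Let $T=\BoC^*$ scale the Higgs field with weight $1$, write $\HO^*_T(\mathrm{pt})=\BoQ[\hbar]$, and denote by $\CA^T$ and $\CA^{T,\nil}$ the equivariant CoHAs. Choose a homogeneous basis of $\Phi(\Fs^+)$ made of classes $\tau\cap\be_v$, with $\tau$ a polynomial in the tautological classes, and order it by non-increasing slope. The same expressions define elements of $\CA^T$.

\begin{theorem}\label{theorem:equivariant}
\begin{enumerate}
 \item The ordered monomials in these elements form a topological $\BoQ[\hbar]$-basis of $\CA^T$. In particular, $\CA^T$ is a flat deformation of $\widehat{\BoU}(\Fs^+)$.
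 \item The basis elements of weights $(0,1)$ and $(1,d)$, $d\in\BoZ$, generate a dense $\BoQ[\hbar]$-subalgebra of $\CA^T$.
 \item The pushforward $\CA^{T,\nil}\to\CA^T$ is injective. Its image has the topological basis $\{\hbar^{\ell(M)}M\}$, where $M$ runs over the ordered monomials and $\ell(M)$ is the number of factors of $M$.
\end{enumerate}
\end{theorem}

Part (3) is a counterpart of the Rees algebras of \cite{Hen26}. For tripled quivers, a similar nilpotency condition is studied by Jindal and Negu\c{t} \cite{JN26}. We do not obtain defining relations for the deformation $\CA^T$.

Sections~\ref{section:coha} and~\ref{section:nilpotent} contain the geometric preparations, and the three theorems are proved in Section~\ref{section:proofs}.

\subsection*{Conventions and Notations}
Stacks are over $\BoC$ and all homology groups have coefficients in $\BoQ$. Brackets, derivations and symmetric algebras obey the sign rule for the cohomological degree. In an ordered monomial, no odd factor is repeated. We set $\delta=(0,1)$, $\lambda=(1,0)$ and $\CT=\Sym(\Ft)$.

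\section{The CoHA of Higgs sheaves, tautological classes and the semistable locus}
\label{section:coha}

\subsection{The product}\label{subsection:product}
The stack $\Coh_v$ is smooth of dimension $0$. Higgs sheaves are the same as properly supported coherent sheaves on $T^*E=E\times\BoA^1$. For two of them, $\mathbf F'=(F',\phi')$ and $\mathbf F''=(F'',\phi'')$, we have
\begin{equation}\label{eq:rhom}
 \RHom(\mathbf F'',\mathbf F')[1]=\Cone\bigl(\RHom_E(F'',F')\xrightarrow{f\mapsto\phi'f-f\phi''}\RHom_E(F'',F')\bigr).
\end{equation}
This defines a perfect complex of rank $0$ and amplitude $[-1,1]$ on $\FM_v\times\FM_w$. Its total space is the stack $\mathfrak E_{v,w}$ of extensions $0\to\mathbf F'\to\mathbf F\to\mathbf F''\to0$, where $F'$ has class $v$ and $F''$ has class $w$. In the correspondence
\[
 \FM_v\times\FM_w\xleftarrow{\ q\ }\mathfrak E_{v,w}\xrightarrow{\ p\ }\FM_{v+w},
\]
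the map $p$ is proper and $q$ has a virtual pullback $q^!$ of degree $0$. The product is $a*b=p_*q^!(a\boxtimes b)$, see \cite{SS20,KV23}. Thus the left factor is the subobject. We use freely that $q^!$ commutes with cap products, with restriction to open substacks, and with proper pushforward after base change \cite{Kha19}. Restricting the correspondence to nilpotent Higgs sheaves defines $\CA^{\nil}$, and the pushforward $\iota\colon\CA^{\nil}\to\CA$ is a morphism of algebras. All of this also holds $T$-equivariantly.

For an open substack $\FU\subset\Coh_v$, the words ``over $\FU$'' refer to its preimage in $\FM_v$ or $\Lambda_v$. In each degree, Borel--Moore homology is the inverse limit of the homologies over the open substacks $\FU$ of finite type. The product is continuous for the resulting topology.

We record a consequence of the Gysin sequence for a finite type stack with a $T$-action. The graded dimension of $\HO^{\BM,T}_*$ is at most that of $\HO^{\BM}_*\otimes\BoQ[\hbar]$. The forgetful map $\HO^{\BM,T}_*\to\HO^{\BM}_*$ is onto if and only if $\HO^{\BM,T}_*$ has no $\hbar$-torsion. In that case it is the reduction modulo $\hbar$, and homogeneous lifts of a basis form a $\BoQ[\hbar]$-basis.

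\subsection{Tautological classes}
The Chern character is additive in exact sequences. By the projection formula, $\Ft$ therefore acts on each of our algebras by derivations.

For $v=(r,d)\in\BoQ^2\setminus\{0\}$, choose $\alpha,\beta\in\BoQ$ with $r\beta-d\alpha=1$. Let $R_v$ be the free supercommutative algebra on a generator $u$ of degree $2$ and generators $\xi_1,\xi_2$ of degree $1$. We make it a $\CT$-algebra by
\begin{equation}\label{eq:Rv}
 \sfa(f)\mapsto rf+\alpha\,\xi_1\xi_2f',\qquad\sfb(f)\mapsto df+\beta\,\xi_1\xi_2f',\qquad\sfc_i(f)\mapsto\xi_if.
\end{equation}
Replacing $(\alpha,\beta)$ by $(\alpha,\beta)+s(r,d)$ amounts to the substitution $u\mapsto u+s\xi_1\xi_2$, so the $\CT$-algebra $R_v$ does not depend on this choice. The map $\CT\to R_v$ is onto, since it sends $\sfc_i(1)$ to $\xi_i$ and $\beta\sfa(u)-\alpha\sfb(u)$ to $u$.

Let $\Coh^{\sst}_v$ be the semistable locus. If $v$ is primitive, then $\Coh_v^{\sst}\cong E\times B\Gm$. If moreover $r>0$, the determinant identifies the coarse space with $\Pic^d(E)$ \cite{Ati57}.

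\begin{lemma}\label{lemma:primitive}
If $v\in\Gamma$ is primitive, then $\HO^*(\Coh_v^{\sst})\cong R_v$ as $\CT$-algebras, and $u$ restricts to the standard generator of $\HO^2(B\Gm)$. For $v=\delta$ and $v=\lambda$, the class $\xi_1\xi_2$ has integral $-1$ on the coarse space.
\end{lemma}
\begin{proof}
Put $\xi_i=\sfc_i(1)$ and $\pi=\xi_1\gamma_1+\xi_2\gamma_2$, so that $\pi^2=2\xi_1\xi_2\omega$. The class $\pi$ is the mixed K\"unneth component of the diagonal if $r=0$, and of the first Chern class of a Poincar\'e line bundle if $r>0$. In both cases $\pi^2$ has integral $-2$. Hence $\xi_1\xi_2$ has integral $-1$, and $\xi_1,\xi_2$ is a basis of $\HO^1$.

If $v=\delta$, then $\ch(\CF)=e^u[\Delta]=e^u(-\xi_1\xi_2+\pi+\omega)$. This is \eqref{eq:Rv} with $(\alpha,\beta)=(-1,0)$.

If $r>0$, let $\CP$ be a universal bundle on the product of the coarse space and $E$. The two direct images of $\mathcal End(\CP)$ on the coarse space are its structure sheaf and its tangent bundle. Thus $\chi(\CP,\CP)=0$, which means $2r\ch_2(\CP)=c_1(\CP)^2$. It follows that $\ch(\CF)=r\exp(c_1(\CF)/r)$. Writing $c_1(\CF)=ru+\pi+d\omega$, we get
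\[
 \ch(\CF)=e^u\bigl(r+\pi+(d+\xi_1\xi_2/r)\omega\bigr).
\]
This is \eqref{eq:Rv} with $(\alpha,\beta)=(0,1/r)$.
\end{proof}

\subsection{The semistable CoHAs}\label{subsection:semistable}
Let $v_0\in\Gamma$ be primitive. The homologies over the stacks $\Coh^{\sst}_{mv_0}$, $m\geq0$, form an algebra $\CB=\CB(v_0)$, with variants $\CB^{\nil}$, $\CB^T$ and $\CB^{T,\nil}$. The restriction $\bigoplus_m\CA_{mv_0}\to\CB$ is a morphism of algebras, because subsheaves and quotients of the same slope of a semistable sheaf are semistable.

There is a Fourier--Mukai equivalence of $D^b(E)$ taking torsion sheaves of length $m$ to semistable sheaves of class $mv_0$, for all $m$ \cite[Chapter~14]{Pol03}. It preserves the complexes \eqref{eq:rhom}, the extension correspondences, scalar endomorphisms and nilpotent endomorphisms. Hence it gives isomorphisms $\CB(\delta)\cong\CB(v_0)$ for all four variants, and it sends $\be_{m\delta}$ to $\be_{mv_0}$.

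Write $\HO^*(\Coh^{\sst}_{v_0})=\HO^*(E)[D]$, where $D$ is the standard generator of $\HO^2(B\Gm)$. Consider the Lie superalgebra
\[
 \Fw=\bigoplus_{m\geq1}\Fw_m,\qquad\Fw_m=\zeta^m\HO^*(E)[D],\qquad[\zeta^mg,\zeta^nh]=\zeta^{m+n}\bigl(n(\partial_Dg)h-mg\,\partial_Dh\bigr),
\]
with $\deg(\zeta^mg)=\deg g-2$. It is generated by $\Fw_1$. The next statement is \cite[Theorem~B and the corollary following it]{MMSV23} for the surface $E\times\BoA^1$, which has pure cohomology and vanishing Chern classes, transported from $\delta$ to $v_0$. It does not depend on the convention for the order of the factors, since $\zeta^mg\mapsto(-1)^{m-1}\zeta^mg$ changes the sign of the bracket.

\begin{theorem}[Mellit--Minets--Schiffmann--Vasserot]\label{theorem:MMSV}
There is an isomorphism of graded algebras $\BoU(\Fw)\cong\CB$ sending $\zeta g$ to $g\cap\be_{v_0}$.
\end{theorem}

\begin{lemma}\label{lemma:module}
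The subspace $\Fw_m\subset\CB$ is a $\CT$-submodule, isomorphic to $R_{mv_0}$ with the generator placed in degree $-2$.
\end{lemma}
\begin{proof}
Let $\tau\in\Ft$ have image $\tau_0\in\HO^*(E)[D]$. The map $\zeta^mg\mapsto m\zeta^m\tau_0g$ is a derivation of $\Fw$: it is the bracket with an antiderivative of $\tau_0$, if one allows $m=0$ in the formula above. It agrees with the derivation $\tau$ on $\Fw_1$, hence on all of $\Fw$. By Lemma~\ref{lemma:primitive}, the action on $\Fw_m$ is given by $m$ times the formulas \eqref{eq:Rv} for $v_0$. Taking $m\xi_1,m\xi_2$ as new generators gives the formulas for $mv_0$.
\end{proof}

\begin{lemma}\label{lemma:nonzero}
The class $\be_{mv_0}$ is nonzero in $\CB$.
\end{lemma}
\begin{proof}
We may assume that $v_0=\delta$. Let $\FU\subset\Coh_{m\delta}$ be the open substack of sheaves isomorphic to $\CO_Z$ for an effective divisor $Z$. Over $\FU$, the stack $\FM_{m\delta}$ is a vector bundle $\CV$ of rank $m$ with fibres $\HO^0(\CO_Z)$, and the scalars form a trivial line subbundle. Under Poincar\'e duality, $\be_{m\delta}$ restricts to $c_{m-1}(\CV)\in\HO^*(\FU)$. Pull this class back to a linear system $|Z|\cong\BoP^{m-1}$. In K-theory, $\CV$ becomes
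\[
 R\Gamma(\CO_E)-R\Gamma(\CO_E(-Z))\otimes\CO(-1)=\CO(-1)^{\oplus m}.
\]
So $c_{m-1}(\CV)$ has integral $(-1)^{m-1}m\neq0$.
\end{proof}

\section{The nilpotent restriction and PBW bases}
\label{section:nilpotent}

In this section we show that $\CA$ is the completed enveloping algebra of
\[
 \hg\coloneqq\bigoplus_{v\in\Gamma}\hg_v,\qquad\hg_v\coloneqq\{\tau\cap\be_v\colon\tau\in\CT\}\subset\CA_v,
\]
which plays the role of the affinized BPS Lie algebra. The idea of singling out such a Lie algebra by the eigenvalues of an endomorphism is that of \cite{Dav22,DHKSV26}. In genus one, the Higgs field itself can serve as this endomorphism. We then need neither vanishing cycles nor a coproduct.

\subsection{Higgs sheaves with one eigenvalue}
For $v\in\Gamma$, let $\FZ_v\subset\FM_v$ be the closed substack where $\phi$ has a single eigenvalue. Up to nilpotents, $((F,\phi),s)\mapsto(F,\phi+s)$ identifies $\Lambda_v\times\BoA^1$ with $\FZ_v$. Indeed, $s$ is the normalized trace of $\phi+s$ on the global sections of a large twist of $F$. Pushing forward $a\boxtimes[\BoA^1]$ defines $\CT$-linear maps of degree $-2$
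\[
 \sigma\colon\CA^{\nil}_v\to\CA_v,\qquad\sigma\colon\CA^{T,\nil}_v\to\CA^T_v.
\]
They send the class $[\Coh_v]$ of the zero section to $\be_v$. They are defined over any open substack of $\Coh_v$. Over one of finite type, the image of $\sigma$ consists of the classes vanishing on the complement of $\FZ_v$.

\begin{lemma}\label{lemma:sweep}
\begin{enumerate}
 \item On $\CA_v^{T,\nil}$ we have $\iota=\hbar\sigma$.
 \item If $a\in\CA^{T,\nil}_v$ and $b\in\CA^{T,\nil}_w$, then $[\sigma(a),\sigma(b)]$ vanishes on the complement of $\FZ_{v+w}$. The same is true without $T$.
\end{enumerate}
Both statements also hold for the semistable algebras.
\end{lemma}
\begin{proof}
Part (1) is the equality $[0]=\hbar[\BoA^1]$ in equivariant Borel--Moore homology.

For (2), write $a'$ and $b'$ for the classes on $\FZ_v$ and $\FZ_w$ defined by $a$ and $b$. By base change, $\sigma(a)*\sigma(b)$ is computed by the part of $\mathfrak E_{v,w}$ lying over $\FZ_v\times\FZ_w$. If the middle term of such an extension is not in $\FZ_{v+w}$, then the eigenvalues of the two outer terms differ. The complex \eqref{eq:rhom} is then acyclic, $q$ is an isomorphism, and $p$ is the direct sum map. So on the complement of $\FZ_{v+w}$, the product is the pushforward of $a'\boxtimes b'$ by the direct sum map. This expression is supersymmetric in $a$ and $b$.
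\end{proof}

For every $v\in\Gamma$, fix homogeneous elements $\tau_{v,i}\in\CT$ whose images form a basis of $R_v$. Put
\[
 n_{v,i}=\tau_{v,i}\cap[\Coh_v],\qquad e_{v,i}=\tau_{v,i}\cap\be_v=\sigma(n_{v,i}),
\]
both with and without $T$. We fix a total order on the pairs $(v,i)$ along which the slope is non-increasing.

\subsection{The case of one slope}

\begin{proposition}\label{proposition:slope}
Let $v_0\in\Gamma$ be primitive.
\begin{enumerate}
 \item In $\CB$, the map $\tau\mapsto\tau\cap\be_{mv_0}$ induces an isomorphism $R_{mv_0}\cong\Fw_m$.
 \item The ordered monomials in the $e_{mv_0,i}$ form a $\BoQ[\hbar]$-basis of $\CB^T$. The ordered monomials in the $n_{mv_0,i}$ form a $\BoQ[\hbar]$-basis of $\CB^{T,\nil}$.
\end{enumerate}
\end{proposition}
\begin{proof}
In weight $v_0$, every Higgs field on a semistable sheaf is scalar. Hence in this weight $\sigma$ is bijective and all classes have equivariant lifts. Since $\CB$ is generated in weight $v_0$, the map $\CB^T\to\CB$ is onto, and $\CB^T$ is free over $\BoQ[\hbar]$. By Lemma~\ref{lemma:sweep}(2), the image of $\sigma$ in $\CB^T$ is a Lie subalgebra. Therefore there is a homogeneous family $(n_j)$ in $\CB^{T,\nil}$ with the following property:
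\begin{equation}\label{eq:property}
 \text{the classes $\sigma(n_j)$ reduce modulo $\hbar$ to a basis of $\Fw$.}
\end{equation}

Take any such family, with any total order. By Theorem~\ref{theorem:MMSV} and the PBW theorem, the ordered monomials in the $\sigma(n_j)$ form a basis of $\CB^T$. By Lemma~\ref{lemma:sweep}(1),
\begin{equation}\label{eq:monomials}
 \hbar\,\sigma(n_{j_1}*\dots*n_{j_k})=\iota(n_{j_1}*\dots*n_{j_k})=\hbar^k\sigma(n_{j_1})*\dots*\sigma(n_{j_k}).
\end{equation}
So the ordered monomials in the $n_j$ are linearly independent over $\BoQ[\hbar]$. They span a submodule with the graded dimension of $\Sym(\Fw[-2])\otimes\BoQ[\hbar]$.

We now bound $\CB^{T,\nil}$ from above, and we may take $v_0=\delta$. The stack $\Lambda_{m\delta}$ has a finite stratification by Jordan types $(m_k)_{k\geq1}$, with $\sum km_k=m$. Each stratum is an iterated vector bundle stack of relative dimension $0$ over $\prod_k\Coh_{m_k\delta}$, see \cite[\S3]{Sch16} and \cite{SS20}. Moreover, $\HO^*(\Coh_{l\delta})\cong\Sym^l(\HO^*(E)[D])$ \cite{Hei12}. Hence the graded dimension of $\CB^{\nil}$ is at most that of $\bigotimes_{k\geq1}\Sym(\Fw_k[-2])=\Sym(\Fw[-2])$. It follows that the ordered monomials in the $n_j$ form a basis of $\CB^{T,\nil}$, and so reduce to a basis of $\CB^{\nil}$.

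Divide \eqref{eq:monomials} by $\hbar$ and set $\hbar=0$. We see that the non-equivariant map $\sigma$ kills the monomials with at least two factors, so its image is exactly $\Fw$. In particular, $\be_{mv_0}\in\Fw_m$. It has degree $-2$ and is nonzero by Lemma~\ref{lemma:nonzero}, so (1) follows from Lemma~\ref{lemma:module}. By (1), the family $(n_{mv_0,i})$ has property \eqref{eq:property}, and this gives (2).
\end{proof}

\subsection{All slopes}
A Harder--Narasimhan (HN) type of weight $v$ is a sequence $(v_1,\dots,v_s)$ in $\Gamma$ with sum $v$ and strictly decreasing slopes. Types are partially ordered by their polygons, and only finitely many lie below a given one. We number them $\kappa_0=(v),\kappa_1,\kappa_2,\dots$ in a way that refines the partial order. The sheaves of types $\kappa_0,\dots,\kappa_n$ form an open substack $\FU_n\subset\Coh_v$ of finite type, and the $\FU_n$ are cofinal among such substacks. An ordered monomial also has a type, obtained by adding the weights of its factors of equal slope.

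\begin{proposition}\label{proposition:PBW}
The ordered monomials in the $e_{w,i}$ of type $\kappa_j$ vanish over $\FU_n$ if $j>n$. Those with $j\leq n$ form a basis of the Borel--Moore homology of $\FM_v$ over $\FU_n$. The same holds for the $n_{w,i}$ and $\Lambda_v$. These statements are valid both $T$-equivariantly, over $\BoQ[\hbar]$, and non-equivariantly, over $\BoQ$.
\end{proposition}
\begin{proof}
The four cases have the same proof. Write $\kappa_n=(v_1,\dots,v_s)$. A monomial of this type is a product $M_1*\dots*M_s$, where $M_k$ has weight $v_k$ and all its factors have the same slope. It is pushed forward from the stack of filtered Higgs sheaves with subquotients of classes $v_1,\dots,v_s$. A sheaf with such a filtration has HN polygon on or above that of $\kappa_n$, and in case of equality the filtration is the HN filtration. This proves the vanishing statement.

Every endomorphism preserves the HN filtration. So over $\FU_n$, the stack of filtered Higgs sheaves maps properly and bijectively onto the closed stratum $\mathfrak S$ where $F$ has type $\kappa_n$, and the two have the same Borel--Moore homology. If all slopes of $F'$ exceed those of $F''$, then
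\[
 \Ext^2(\mathbf F'',\mathbf F')=\Hom(\mathbf F',\mathbf F'')^*=0.
\]
Hence, on this locus, the passage to subquotients is an iterated vector bundle stack over the product of the semistable loci, and the virtual pullback is an isomorphism. By Proposition~\ref{proposition:slope}(2) and the K\"unneth formula, the monomials of type $\kappa_n$ restrict over $\FU_n$ to the pushforwards of a basis of $\HO^{\BM}_*(\mathfrak S)$.

We conclude by induction on $n$. The homology over $\FU_{n-1}$ is spanned by restrictions of global classes. So the long exact sequence for $\mathfrak S$ and its open complement breaks into short exact sequences, which give the required basis over $\FU_n$.
\end{proof}

In particular, all these equivariant homology groups are free over $\BoQ[\hbar]$. If $N$ is an ordered monomial with $k\geq1$ factors in the $n_{w,i}$, and $M$ is the corresponding monomial in the $e_{w,i}$, we obtain as in \eqref{eq:monomials}
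\begin{equation}\label{eq:rees}
 \iota(N)=\hbar^kM,\qquad\sigma(N)=\hbar^{k-1}M.
\end{equation}

\begin{corollary}\label{corollary:lie}
\begin{enumerate}
 \item The space $\hg_v$ consists of the classes in $\CA_v$ that vanish on the complement of $\FZ_v$. It has the basis $(e_{v,i})$, and restriction to the semistable locus is injective on it.
 \item The map $\tau\mapsto\tau\cap\be_v$ induces an isomorphism $R_v\cong\hg_v$.
 \item The space $\hg$ is a Lie subalgebra of $\CA$, and $\widehat{\BoU}(\hg)\cong\CA$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $a\in\CA_v$ vanish on the complement of $\FZ_v$. Over $\FU_n$, it lies in the image of $\sigma$. By Proposition~\ref{proposition:PBW} and by \eqref{eq:rees} with $\hbar=0$, it is a linear combination of the $e_{v,i}$ over $\FU_n$. The coefficients can be read over $\FU_0=\Coh_v^{\sst}$, so they do not depend on $n$. Thus $a$ is in the span of the $e_{v,i}$. Conversely, every element of $\hg_v$ vanishes on the complement of $\FZ_v$. This proves (1).

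Part (2) follows from (1) and Proposition~\ref{proposition:slope}(1). By (1) and Lemma~\ref{lemma:sweep}(2), $\hg$ is closed under the bracket. By Proposition~\ref{proposition:PBW}, the induced map $\BoU(\hg)\to\CA$ sends a PBW basis to a topological basis. Finally, the left ideal generated by the elements of slope $<\nu$ is spanned by the ordered monomials whose last factor has slope $<\nu$. In a given weight, the HN types with all slopes $\geq\nu$ form finite sets, which exhaust all types as $\nu\to-\infty$. So the two completions agree.
\end{proof}

\section{Determination of the Lie bracket and proofs of the main results}
\label{section:proofs}

By Corollary~\ref{corollary:lie}(2) and Lemma~\ref{lemma:model}, there is a unique $\Ft$-linear bijection
\[
 \Phi\colon\Fs^+\to\hg,\qquad\Phi(z^v\partial_u)=\epsilon_v\be_v,\qquad\epsilon_{(r,d)}\coloneqq(-1)^{rd+1}.
\]
It preserves weights and degrees. We must prove that it preserves the bracket. The following lemma is the degree argument on which the proof rests.

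\begin{lemma}\label{lemma:hom}
For $v,w\in\Gamma$, the space of $\Ft$-linear maps $\Fs_v\otimes\Fs_w\to\Fs_{v+w}$ of cohomological degree $0$ is one-dimensional. It is spanned by the Lie bracket, which is surjective.
\end{lemma}
\begin{proof}
By Lemma~\ref{lemma:model}, we are considering the $\CT$-linear maps $B\colon R_v\otimes R_w\to R_{v+w}$ that lower degrees by $2$. Write $v=(r',d')$, $w=(r'',d'')$ and $v+w=(r,d)$. Replacing $\sfa$ by $\sfa+s\sfb$ turns $R_{(r,d)}$ into $R_{(r+sd,d)}$. Choosing a general $s\in\BoQ$, we may therefore assume that $r'$, $r''$ and $r$ are nonzero. We take $\alpha=0$ in \eqref{eq:Rv} for all three algebras.

Denote the generators of $R_v$ and $R_w$ by $u',\xi_i'$ and $u'',\xi_i''$. The image of $\CT$ in $R_v\otimes R_w$ contains $r'u'+r''u''$ and $\xi_i'+\xi_i''$. So $R_v\otimes R_w$ is generated as a $\CT$-algebra by
\[
 t=u'-u'',\qquad\eta_i=\xi_i'/r'-\xi_i''/r''\quad(i=1,2).
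\]
The following elements of $\CT$ vanish in $R_{v+w}$, and we list their images in $R_v\otimes R_w$:
\begin{align*}
 r\,\sfa(u^2)-\sfa(u)^2&\longmapsto r'r''\,t^2,\\
 r\,\sfc_i(u)-\sfa(u)\sfc_i(1)&\longmapsto r'r''\,t\eta_i,\\
 r\,\sfb(u)-d\,\sfa(u)-\sfc_1(1)\sfc_2(1)&\longmapsto(r''d'-r'd'')\,t+r'r''\,\eta_1\eta_2.
\end{align*}
Being $\CT$-linear, $B$ kills the ideal generated by these images. The quotient by this ideal is generated as a $\CT$-module by $1,\eta_1,\eta_2,t$, of degrees $0,1,1,2$. Since $R_{v+w}$ vanishes in negative degrees and is one-dimensional in degree $0$, we get
\[
 B(1)=B(\eta_1)=B(\eta_2)=0,\qquad B(t)\in\BoQ.
\]
Thus $B$ is determined by one scalar, and it is surjective if this scalar is nonzero. The bracket is $\Ft$-linear by the Jacobi identity. It is nonzero because $[z^v\partial_u,z^wu\theta_1]=z^{v+w}\theta_1$.
\end{proof}

\begin{corollary}\label{corollary:scalars}
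There are scalars $c(v,w)\in\BoQ$ such that
\[
 [\Phi(a),\Phi(b)]=c(v,w)\,\Phi([a,b])\qquad\text{for all }a\in\Fs_v,\ b\in\Fs_w.
\]
The formula $p_vp_w=c(v,w)p_{v+w}$ defines a commutative and associative product on $\bigoplus_{v\in\Gamma}\BoQ p_v$.
\end{corollary}
\begin{proof}
The bracket of $\hg$ has degree $0$, and it is $\Ft$-linear because $\Ft$ acts by derivations. So the scalars exist by Lemma~\ref{lemma:hom}. Antisymmetry of the two brackets gives $c(v,w)=c(w,v)$.

Take $a_1=z^{v_1}\partial_u$, $a_2=z^{v_2}\partial_u$ and $a_3=z^{v_3}u^2\theta_1$. Then $[a_1,a_2]=0$, so $\Phi(a_1)$ and $\Phi(a_2)$ commute. Also,
\[
 [a_1,[a_2,a_3]]=[a_2,[a_1,a_3]]=2z^{v_1+v_2+v_3}\theta_1\neq0.
\]
The Jacobi identity in $\hg$ now reads $p_{v_1}(p_{v_2}p_{v_3})=p_{v_2}(p_{v_1}p_{v_3})$. For a commutative product, this is associativity.
\end{proof}

To find the scalars, we compute two families of brackets geometrically.

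\begin{lemma}\label{lemma:two-brackets}
Write $\xi_i=\sfc_i(1)$. For $r\geq1$ and $d\in\BoZ$,
\[
 [\be_{(r,d)},\xi_1\xi_2\cap\be_\delta]=(-1)^rr\,\be_{(r,d+1)},\qquad[\xi_1\xi_2\cap\be_\lambda,\be_{(r,1)}]=-\be_{(r+1,1)}.
\]
\end{lemma}
\begin{proof}
In each bracket, let $v$ and $w$ be the weights of the first and second entries. By Corollary~\ref{corollary:lie}, it is enough to work over $\FU=\Coh^{\sst}_{v+w}$. Since $\mu(w)>\mu(v+w)$, no sheaf in $\FU$ has a subsheaf of class $w$. So only the product in the written order contributes.

Let $\widetilde\FU$ be the stack of exact sequences $0\to F'\to F\to F''\to0$ with $F\in\FU$ and $F'$ of class $v$. We have $\Hom(F'',F')=0$. In the first case this holds because $F''$ is torsion and $F'$ is locally free. In the second case it holds because $F'$ is a line bundle of degree $0$ and $F$ is stable of positive slope. Therefore $\CV=\Ext^1_E(F'',F')$ is a vector bundle on $\widetilde\FU$, of rank $r$ in the first case and $1$ in the second. None of these sequences splits, so the extension class is a nowhere vanishing section $\varepsilon$ of $\CV$.

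Give $F'$ and $F''$ scalar Higgs fields $s'$ and $s''$. The complex \eqref{eq:rhom} becomes $\CV\xrightarrow{s'-s''}\CV$ in degrees $0$ and $1$. So $q^!(\be_v\boxtimes\be_w)$ is the localized Euler class of the section $(s'-s'')\varepsilon$ of $\CV$ on $\widetilde\FU\times\BoA^2$. By the excess intersection formula, it equals
\[
 c_{\operatorname{rk}\CV-1}(\CV)\cap[\widetilde\FU\times\BoA^1],
\]
where $\BoA^1$ is the diagonal $s'=s''$. On this locus the Higgs field of $F$ is scalar. It remains to integrate $\xi_1\xi_2\,c_{\operatorname{rk}\CV-1}(\CV)$ along the fibres of $\widetilde\FU\to\FU$, which is smooth and proper in both cases.

In the first case, the fibre over $F$ is the projective bundle $\BoP(F)\to E$ of quotients of length one. By Lemma~\ref{lemma:primitive}, $\xi_1\xi_2$ is minus the class of a fibre $\BoP^{r-1}$ of this bundle. On $\BoP^{r-1}$, we have in K-theory
\[
 \CV=\RHom_E(F'',F'')-\RHom_E(F'',F)=\CO(-1)^{\oplus r}.
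\]
The integral is therefore $-(-1)^{r-1}r$.

In the second case, $\Hom(L,F)$ has dimension $1$ and $\Ext^1(L,F)=0$ for every $L\in\Pic^0(E)$. So the fibre over $F$ is $\Pic^0(E)$, and the integral is $-1$ by Lemma~\ref{lemma:primitive}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
By Corollaries~\ref{corollary:lie}(3) and~\ref{corollary:scalars}, we only have to show that $c(v,w)=1$ for all $v,w\in\Gamma$.

By Lemma~\ref{lemma:model}, the element $\xi_1\xi_2$ corresponds to $y\,x\partial_x$ in weight $\delta$, and to $-x\,y\partial_y$ in weight $\lambda$. In $\Fs$ we have
\[
 [z^{(r,d)}\partial_u,\,y\,x\partial_x]=-r\,z^{(r,d+1)}\partial_u,\qquad[-x\,y\partial_y,\,z^{(r,1)}\partial_u]=-z^{(r+1,1)}\partial_u.
\]
Moreover, $\epsilon_{(r,d)}\epsilon_\delta=(-1)^{r+1}\epsilon_{(r,d+1)}$ and $\epsilon_\lambda\epsilon_{(r,1)}=\epsilon_{(r+1,1)}$. Comparing with Lemma~\ref{lemma:two-brackets} gives
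\begin{equation}\label{eq:known}
 p_\delta\,p_{(r,d)}=p_{(r,d+1)},\qquad p_\lambda\,p_{(r,1)}=p_{(r+1,1)}\qquad(r\geq1).
\end{equation}
Hence $p_\delta p_\lambda p_{r\lambda}=p_{(r+1,1)}=p_\delta p_{(r+1)\lambda}$, which shows that $c(\lambda,r\lambda)=1$ for all $r\geq1$.

We transfer this equality to torsion sheaves. Let $v_0\in\{\delta,\lambda\}$ and $s\in\BoQ$. In the notation of Lemma~\ref{lemma:model}, the element $u+s\xi_1\xi_2\in R_{v_0}$ corresponds to $z^{v_0}(u\partial_u-N+sH)$, and
\[
 [z^{v_0}(u\partial_u-N+sH),\,z^{mv_0}\partial_u]=-(m+1)z^{(m+1)v_0}\partial_u.
\]
Since $\epsilon_{kv_0}=-1$ for all $k$, it follows that for every $s$,
\[
 [(u+s\xi_1\xi_2)\cap\be_{v_0},\be_{mv_0}]=(m+1)\,c(v_0,mv_0)\,\be_{(m+1)v_0}.
\]
The classes $u+s\xi_1\xi_2$ are exactly the classes in $\HO^2(\Coh^{\sst}_{v_0})$ that restrict to the standard generator on $B\Gm$. The Fourier--Mukai isomorphism $\CB(\delta)\cong\CB(\lambda)$ of \S\ref{subsection:semistable} preserves this condition and matches $\be_{k\delta}$ with $\be_{k\lambda}$. With Lemma~\ref{lemma:nonzero}, this yields $c(\delta,m\delta)=c(\lambda,m\lambda)=1$.

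We now know that $p_\delta p_v=p_{v+\delta}$ for all $v\in\Gamma$, and that $p_{r\lambda}=p_\lambda^r$. So multiplication by $p_\delta$ is injective, and $p_\delta^n\,p_{(r,d)}=p_\lambda^r\,p_\delta^{d+n}$ for $n\gg0$. Therefore $p_\delta^{2n}p_vp_w=p_\delta^{2n}p_{v+w}$ for $n\gg0$, and $c(v,w)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:nilpotent}]
Let $a$ and $b$ be two of the classes $n_{v,i}\in\CA^{T,\nil}$, and work over some $\FU_n$. By Lemma~\ref{lemma:sweep}(2), we can write $[\sigma(a),\sigma(b)]=\sigma(h)$ for an equivariant class $h$ on the nilpotent cone. Then
\[
 \iota([a,b])=\hbar^2[\sigma(a),\sigma(b)]=\hbar^2\sigma(h)=\iota(\hbar h).
\]
By Proposition~\ref{proposition:PBW} and \eqref{eq:rees}, $\iota$ is injective over $\FU_n$. Hence $[a,b]=\hbar h$ there. Setting $\hbar=0$ and letting $n$ vary, we see that the $n_{v,i}$ supercommute in $\CA^{\nil}$. Their ordered monomials form a topological basis by Proposition~\ref{proposition:PBW}, and the $n_{v,i}$ span a graded space isomorphic to $\Fs^+[-2]$.
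\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:equivariant}]
By Corollary~\ref{corollary:lie}(2), the basis chosen in the statement is of the form $(e_{v,i})$. So (1) follows from Proposition~\ref{proposition:PBW} and Theorem~\ref{theorem:main}, and (3) follows from Proposition~\ref{proposition:PBW} and \eqref{eq:rees}.

For (2), note that the semigroup $\Gamma$ is generated by $\delta$ and the classes $(1,d)$. By the surjectivity in Lemma~\ref{lemma:hom}, the Lie superalgebra $\Fs^+$ is generated in these weights. So the subalgebra in (2) surjects onto the non-equivariant homology over each $\FU_n$. The equivariant homology over $\FU_n$ is bounded below in degree. By the graded Nakayama lemma, the subalgebra surjects onto it too, which is the required density.
\end{proof}

\appendix

\section{The Lie superalgebra $\Fs$ and its weight spaces}
\label{appendix}

\begin{lemma}
The formulas \eqref{eq:bracket} define a Lie superalgebra.
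\end{lemma}
\begin{proof}
The vector field $\{f,g,-\}$ preserves $\Omega$, since its contraction with $\Omega$ is the closed form $\rmd f\wedge\rmd g$. Let $\langle-,-\rangle$ be the alternating form with $\langle\theta_1,\theta_2\rangle=1$, so that $[f\theta,g\theta']=\langle\theta,\theta'\rangle\{f,g,-\}$. The Jacobi identity is clear when at most one entry is odd. For two odd entries, it says that vector fields preserving $\Omega$ are derivations of the Nambu bracket. For three odd entries, it reads
\[
 \{f,g,h\}\bigl(\langle\theta,\theta'\rangle\theta''+\langle\theta',\theta''\rangle\theta+\langle\theta'',\theta\rangle\theta'\bigr)=0.
\]
This holds because an alternating trilinear map on a plane vanishes.
\end{proof}

\begin{lemma}\label{lemma:model}
Let $v=(r,d)\in\Gamma$ and $r\beta-d\alpha=1$. Put $H=d\,x\partial_x-r\,y\partial_y$ and $N=\beta\,x\partial_x-\alpha\,y\partial_y$. The formulas
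\[
 g\mapsto z^v(g\partial_u-g'N),\qquad\xi_ig\mapsto-z^vg\,\theta_i,\qquad\xi_1\xi_2g\mapsto z^vgH\qquad(g\in\BoQ[u])
\]
define an isomorphism of $\CT$-modules $R_v\to\Fs_v$ that lowers degrees by $2$.
\end{lemma}
\begin{proof}
We have $H(z^v)=0$ and $N(z^v)=z^v$, as well as $x\partial_x=rN-\alpha H$ and $y\partial_y=dN-\beta H$. The divergence of $z^v(g\partial_u+hN+kH)$ is $z^v(g'+h)$, so the map is bijective.

We compare the two actions, using \eqref{eq:Rv}. First,
\begin{align*}
 [\sfa(f),z^v(g\partial_u-g'N)]&=z^v\bigl(rfg\,\partial_u-rfg'N-f'g\,x\partial_x\bigr)\\
 &=z^v\bigl(rfg\,\partial_u-r(fg)'N+\alpha f'gH\bigr),
\end{align*}
which is the image of $(rf+\alpha\xi_1\xi_2f')g$. On $z^vg\theta_i$ and on $z^vgH$, the element $\sfa(f)$ acts as multiplication by $rf$. The computation for $\sfb(f)$ is the same, with $(d,\beta)$ in place of $(r,\alpha)$. Finally,
\begin{gather*}
 [\sfc_i(f),z^v(g\partial_u-g'N)]=-z^vfg\,\theta_i,\qquad[\sfc_i(f),z^vg\theta_i]=[\sfc_i(f),z^vgH]=0,\\
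 [\sfc_1(f),-z^vg\theta_2]=z^vfgH=-[\sfc_2(f),-z^vg\theta_1],
\end{gather*}
so $\sfc_i(f)$ acts as multiplication by $\xi_if$.
\end{proof}

\end{document}
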